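\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\swapnumbers
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{setup}[theorem]{Setup}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\td}{\operatorname{td}}

\title{Negative divisors on hyperk\"ahler manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a projective hyperk\"ahler manifold. We determine the optimal lower bound, in terms of $c_2(X)$, for the Beauville-Bogomolov square of a prime divisor on $X$. It is attained only by the Hilbert-Chow divisor of a generalised Kummer variety, and it yields bounded negativity with an explicit constant depending only on the dimension. We also prove a sharp inequality for arbitrary negative definite configurations of divisors.
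\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation and main results}

The negative curves on a K3 surface are completely understood. Each of them has square $-2$, and their configurations are limited by the second Chern class. Given a Dynkin diagram $\Delta$ of type ADE with $k$ vertices, let $K \subset \mathrm{SL}_2(\C)$ be the corresponding finite group and set
$$
\nu(\Delta) := k+1-\frac{1}{|K|}.
$$
The following result is due to Nikulin \cite{Nik75} for disjoint curves, and to Miyaoka \cite{Miy84} and Kobayashi-Todorov \cite{KT87} in general.

\begin{theorem} \label{theorem:K3}
Let $\Delta_1, \ldots, \Delta_l$ be disjoint ADE configurations of $(-2)$-curves on a projective K3 surface. Then $\sum \nu(\Delta_j) \leq 24$. Equality holds if and only if their contraction is the quotient of an abelian surface by a finite group.
\end{theorem}

In higher dimension even a single prime divisor $E$ on a hyperk\"ahler manifold $X$ can have a very negative Beauville-Bogomolov square $q(E)$. The bounded negativity problem asks how negative it can be. Kapustka, Mongardi, Pacienza and Pokora \cite[Prop.4.12]{KMPP19} proved that $q(E) \geq -4 |A_X|$, where $A_X$ is the discriminant group of $H^2(X, \Z)$. This is sharp for Beauville's two series of examples, but it is effective only if one knows the lattice. The SYZ theorem \cite{EM26} and the boundedness theorem of \cite{EFGMS25} imply that a bound exists in every dimension when $b_2(X) \geq 5$, without giving its value.

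Our first result is a sharp bound that involves neither the discriminant nor the Betti numbers. Write $\dim X=2n$, and define the positive rational numbers $c_X$ and $r_X$ by the Fujiki relations
\begin{equation} \label{eqn:fujiki}
\begin{aligned}
\int_X \alpha^{2n} &= (2n-1)!! \, c_X \, q(\alpha)^n, \\
\int_X c_2(X) \, \alpha^{2n-2} &= 24 \, r_X \, (2n-3)!! \, c_X \, q(\alpha)^{n-1}
\end{aligned}
\end{equation}
for $\alpha \in H^2(X, \R)$. One has $r_X=\frac{n+3}{4}$ for the Hilbert scheme $S^{[n]}$ of a K3 surface, and $r_X=\frac{n+1}{4}$ for the generalised Kummer variety $K_n(A)$ (cf. \cite{Bec23}).

\begin{theorem} \label{theorem:main}
Let $X$ be a projective hyperk\"ahler manifold of dimension $2n \geq 4$, and let $E \subset X$ be a prime divisor. Then
$$
q(E) \geq -32 \, r_X.
$$
Equality holds if and only if there exist an abelian surface $A$ and a birational map $X \dashrightarrow K_n(A)$ that sends $E$ to the Hilbert-Chow divisor.
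\end{theorem}

Thus the square of one divisor suffices to recognise generalised Kummer varieties among all hyperk\"ahler manifolds. Together with a theorem of Jiang \cite{Jia23} we obtain bounded negativity in a uniform and effective form:

\begin{corollary} \label{cor:uniform}
Let $X$ be a projective hyperk\"ahler manifold of dimension $2n \geq 4$, and let $E \subset X$ be a prime divisor with $q(E)<0$. Then
$$
q(E) > -32\, n(n+1) \qquad \mbox{and} \qquad |E^{2n}| < 16^n \, (2n)!.
$$
\end{corollary}

The Hilbert-Chow divisor of $K_n(A)$ satisfies $|E^{2n}| > (4e)^n (2n)!$, so in the second inequality the constant $16$ cannot be lowered below $4e$.

Theorem \ref{theorem:main} is the simplest case of a generalisation of Theorem \ref{theorem:K3}. Following \cite{Bou04}, we call a finite set of prime divisors an exceptional family if its Gram matrix for $q$ is negative definite. Join two divisors by an edge if they are not orthogonal. For the form $-q$, every connected component $\Delta$ of this graph is a basis of an irreducible root system (cf. Lemma \ref{lemma:folding}). We set
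$$
w(\Delta) := \frac{1}{2} \min_{E \in \Delta} \, (-q(E)),
$$
and we extend $\nu$ to the diagrams that are not simply laced by
$$
\nu(B_k) = \nu(A_{2k-1}), \quad \nu(C_k)=\nu(D_{k+1}), \quad \nu(F_4)=\nu(E_6), \quad \nu(G_2)=\nu(D_4).
$$
Here $B_k$ ($k \geq 2$) has one short simple root and $C_k$ ($k \geq 3$) has one long simple root.

\begin{theorem} \label{theorem:family}
Let $X$ be a projective hyperk\"ahler manifold of dimension $2n$, and let $\Delta_1, \ldots, \Delta_l$ be the connected components of an exceptional family on $X$. Then
\begin{equation} \label{eqn:main}
\sum_{j=1}^l w(\Delta_j) \, \nu(\Delta_j) \leq 24 \, r_X.
\end{equation}
If equality holds, then $X$ is birational to a finite quotient of an abelian variety. For $n \geq 3$, equality holds if and only if a birational map identifies $X$ and the family with one of the two cases of Example \ref{example:equality}.
\end{theorem}

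\begin{example} \label{example:equality}
Let $A$ be an abelian surface and $n \geq 2$. We use the description of $q$ in \cite{Bea83}.

(a) The Hilbert-Chow divisor of $K_n(A)$ has square $-8(n+1)$. It is a family of type $A_1$, and
$$
w \, \nu = 4(n+1) \cdot \tfrac{3}{2} = 24 \, r_X.
$$

(b) Let $K \neq 1$ be a finite group of automorphisms of the variety $A$ that preserves the two-form and contains no nontrivial translation. The minimal resolution $S$ of $A/K$ is a K3 surface. Consider the exceptional divisors of $S^{[n]} \rightarrow (A/K)^{(n)}$. Every singular point of $A/K$ gives a component with $w=1$, and by Theorem \ref{theorem:K3} these components contribute $24$. The Hilbert-Chow divisor has square $-8(n-1)$ and contributes $6(n-1)$. The sum is $6(n+3) = 24\, r_X$.
\end{example}

\subsection{Strategy of proof and further research}

On a suitable birational model, an exceptional family can be contracted to a variety $Y$ with trivial canonical class. The orbifold second Chern class of $Y$ is nonnegative by Miyaoka and Shepherd-Barron-Wilson \cite{Miy87, SBW94}, and Lu-Taji \cite{LT18} showed that it vanishes only for torus quotients. On an arbitrary manifold with trivial canonical class the resulting inequality depends on a polarisation of $Y$. On a hyperk\"ahler manifold the Fujiki relations compute both $c_2(X)$ and the degree of the singular locus of $Y$, and the polarisation cancels. This gives the exact formula of Theorem \ref{theorem:technical}.

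In the case of equality we have $Y=\C^{2n}/\Gamma$ for a crystallographic group $\Gamma$, and all the point stabilisers define singularities with a symplectic resolution. Bryan, Donagi and Leung \cite{BDL01} studied such quotients for Weyl groups, and Kim, Laza and Martin \cite{KLM} used the classification of these singularities for isotrivial Lagrangian fibrations. We rely on the same classification. Since $\Gamma$ is not known in advance to be a semidirect product, we recover it from the points where $n$ reflection hyperplanes meet. For $n=2$ the classification we quote is incomplete, and the last case of Theorem \ref{theorem:main} is excluded by an arithmetic property of the Chern numbers. We do not list the fourfolds for which a family of several divisors gives equality in \eqref{eqn:main}.

For the Hilbert-Chow divisor of $S^{[n]}$ the ratio $-q(E)/r_X$ tends to $32$, so the constant in Theorem \ref{theorem:main} remains optimal even if one excludes the Kummer type. However we know no counterexample to the following

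\begin{question}
Let $E \subset X$ be a prime divisor with $q(E)<-8 r_X$. Is $E$, up to a birational map, the Hilbert-Chow divisor of some $S^{[n]}$ or $K_n(A)$?
\end{question}

\section{Notations and basic facts}

All varieties are defined over $\C$, and our reference for singularities is \cite{KM98}. A hyperk\"ahler manifold is a simply connected manifold $X$ such that $H^0(X, \Omega^2_X)$ is spanned by a symplectic form. In this paper it is always projective.

We normalise $q$ so that the associated bilinear form on $H^2(X, \Z)$ is integral and primitive. Two distinct prime divisors satisfy $q(E,F) \geq 0$ \cite[Prop.4.2]{Bou04}. A birational map between hyperk\"ahler manifolds is an isomorphism in codimension one and preserves $q$. It also preserves the deformation type \cite{Huy99}, hence $c_X$ and $r_X$.

Let $D$ be a class with $q(D)>0$, and set
$$
\kappa(D) := (2n-3)!! \, c_X \, q(D)^{n-1}>0.
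$$
If $\beta$ and $\gamma$ are orthogonal to $D$, the relations \eqref{eqn:fujiki} and their polarisation give
\begin{equation} \label{eqn:kappa}
\beta \cdot \gamma \cdot D^{2n-2} = \kappa(D) \, q(\beta, \gamma), \qquad c_2(X) \cdot D^{2n-2} = 24 \, r_X \, \kappa(D).
\end{equation}

For $n \geq 2$ one has
\begin{equation} \label{eqn:sqrttd}
\frac{c_X \, r_X^n}{n!} = \int_X \td(X)^{1/2} < 1.
\end{equation}
The equality is the formula of Hitchin-Sawon and Nieper-Wi\ss kirchen \cite{HS01, NW03}, and the inequality is due to Jiang \cite{Jia23}.

\begin{lemma} \label{lemma:r}
Let $X$ be a hyperk\"ahler manifold of dimension $2n \geq 4$. Then $r_X<n(n+1)$.
\end{lemma}

\begin{proof}
The form is primitive, so the greatest common divisor of its values $q(\alpha)$ is $1$ or $2$. By \eqref{eqn:fujiki} the number $2^n (2n-1)!! \, c_X$ is therefore a positive integer. Now \eqref{eqn:sqrttd} gives
$$
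r_X^n < 2^n \, (2n-1)!! \, n! = (2n)! = \prod_{j=1}^n j(2n+1-j) \leq (n(n+1))^n. \qedhere
$$
\end{proof}

The next statement is essentially due to Druel \cite{Dru11}.

\begin{lemma} \label{lemma:contraction}
Let $E_1, \ldots, E_m$ be an exceptional family on a hyperk\"ahler manifold $X$. After replacing $X$ by a birational hyperk\"ahler manifold, there is a birational morphism $X \rightarrow Y$ onto a normal projective variety whose exceptional divisors are exactly the $E_i$.
\end{lemma}

\begin{proof}
Let $L$ be an ample divisor, and let $D=L+\sum a_i E_i$ be the unique $\Q$-divisor of this form that is orthogonal to all the $E_i$. The Gram matrix is negative definite, its entries off the diagonal are nonnegative, and $q(L,E_i)>0$. Hence $a_i \geq 0$ for all $i$. It follows that $q(D,F)>0$ for every prime divisor $F$ that is not in the family, and that $q(D)=q(D,L)>0$.

Thus $D$ is big and lies in the closure of the birational K\"ahler cone \cite{Huy03}. It becomes nef on a birational hyperk\"ahler model \cite[Thm.1.2]{MZ13}, where it is semiample by the basepoint free theorem. The associated morphism contracts a prime divisor $F$ if and only if $F \cdot D^{2n-1}=0$, that is if and only if $q(D,F)=0$.
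\end{proof}

Let $Y$ be a projective variety of dimension $d$ with canonical singularities. Outside a closed subset of codimension at least three, $Y$ is locally analytically isomorphic to $\C^2/K \times \C^{d-2}$ with $K \subset \mathrm{SL}_2(\C)$ finite. If $H$ is very ample, a general complete intersection surface $\bar S$ of members of $|H|$ avoids this subset. The number $\hat c_2(Y) \cdot H^{d-2}$ is the integral over $\bar S$ of the second Chern class of the orbifold tangent bundle of $Y$.

\begin{theorem} \label{theorem:orbifold} \cite{Miy87, SBW94, LT18}
Let $Y$ be a projective variety of dimension $d$ with canonical singularities and $K_Y \equiv 0$, and let $H$ be very ample. Then $\hat c_2(Y) \cdot H^{d-2} \geq 0$. Equality holds if and only if $Y$ is the quotient of an abelian variety by a finite group acting freely in codimension one.
\end{theorem}

Let $V$ be a complex symplectic vector space of dimension $2n$, and let $P \subset \mathrm{Sp}(V)$ be a finite group. A reflection is an element of finite order whose fixed locus has codimension two. The fixed locus is its mirror. We say that $P$ is irreducible if $V$ is not the direct sum of two nonzero invariant symplectic subspaces. There are two standard examples:
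\begin{itemize}
\item $\fS_{n+1}$ acting on $Q_n \otimes \C^2$, where $Q_n$ is the root lattice of type $A_n$. Its $\binom{n+1}{2}$ mirrors form one orbit, and their pointwise stabilisers have order two.
\item $K \wr \fS_n$ acting on $(\C^2)^n$, where $1 \neq K \subset \mathrm{SL}_2(\C)$. Its mirrors form two orbits. The first consists of the $n$ coordinate mirrors, with pointwise stabiliser $K$. The second consists of $|K| \binom{n}{2}$ mirrors with pointwise stabiliser of order two.
\end{itemize}

\begin{theorem} \label{theorem:local}
Suppose that the completion of $V/P$ at the origin has a projective crepant resolution. Then the following holds:
\begin{enumerate}
\item[(a)] $P$ is generated by reflections.
\item[(b)] If $P$ is irreducible and $n \geq 3$, then $P$ is one of the two standard examples.
\item[(c)] If $P$ is irreducible, $n=2$ and $P$ preserves a Lagrangian subspace, then $P$ is $\fS_3$, or $\mu_m \wr \fS_2$, or the Shephard-Todd group $G_4$, whose reflections have order three.
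\end{enumerate}
\end{theorem}

Indeed the resolution extends to $V/P$ by \cite{Kal03}. Then (a) is a theorem of Verbitsky \cite{Ver00} and (c) is contained in \cite{Bel09}. Statement (b) is the outcome of \cite{Bel09, BS16, BST22, BST23}.

\section{Exceptional divisors and the second Chern class}

Throughout this section we are in the following situation:

\begin{setup} \label{setup}
Let $X$ be a hyperk\"ahler manifold of dimension $2n$, and let $\pi \colon X \rightarrow Y$ be a birational morphism onto a normal projective variety. Then $K_Y$ is trivial, $Y$ has canonical singularities and $\pi$ is crepant. Let $H$ be a very ample divisor on $Y$, and set $D:=\pi^*H$ and $\kappa:=\kappa(D)$.

Let $\bar S \subset Y$ be the intersection of $2n-2$ general members of $|H|$. It has Du Val singularities, and $S:=\pi^{-1}(\bar S)$ is its minimal resolution.

We denote by $\Sigma_1, \ldots, \Sigma_l$ the components of codimension two of the singular locus of $Y$, and set $d_j := H^{2n-2} \cdot \Sigma_j$. Let $\tilde \Delta_j$ be the ADE type of $Y$ at a general point of $\Sigma_j$, and let $\Delta_j$ be the set of prime divisors $E \subset X$ with $\pi(E)=\Sigma_j$.
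\end{setup}

The appearance of folded Dynkin diagrams in this setting is well known \cite{Wie03, Mar10}. What we need is the scaling factor.

\begin{lemma} \label{lemma:folding}
In the Setup \ref{setup}, the sets $\Delta_j$ are the connected components of the family of $\pi$-exceptional divisors. Each of them is a basis of an irreducible root system, and
$$
d_j = \kappa \, w(\Delta_j), \qquad \nu(\tilde \Delta_j) \geq \nu(\Delta_j).
$$
If $\Delta_j$ consists of one divisor and $\nu(\tilde \Delta_j) = \nu(\Delta_j)$, then $\tilde \Delta_j=A_1$.
\end{lemma}

\begin{proof}
A $\pi$-exceptional prime divisor $E$ is orthogonal to $D$, so $q(E)<0$ by the index theorem. By \eqref{eqn:kappa} we have $E^2 \cdot D^{2n-2} \neq 0$. Hence $\pi(E)$ has codimension two, and $E$ belongs to some $\Delta_j$.

Over a Zariski open subset of $\Sigma_j$ the fibres of $\pi$ are trees of rational curves with dual graph $\tilde \Delta_j$. The monodromy acts on this graph, and the divisors $E \in \Delta_j$ correspond to its orbits. Let $C_E$ be the sum of the $(-2)$-curves in the orbit given by $E$. The surface $\bar S$ meets $\Sigma_j$ transversally in $d_j$ general points, so $E|_S$ is a disjoint union of $d_j$ copies of $C_E$. By \eqref{eqn:kappa} we obtain
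$$
\kappa \, q(E,F) = E|_S \cdot F|_S = d_j \, C_E \cdot C_F \qquad \forall \ E, F \in \Delta_j.
$$
For the same reason divisors in distinct sets $\Delta_j$ are orthogonal.

If the monodromy is trivial, then $\Delta_j$ has type $\tilde \Delta_j$. Otherwise the orbit sums $C_E$ form a basis of the following type:
$$
\begin{array}{c|cccccc}
\tilde \Delta_j & A_2 & A_{2k} & A_{2k-1} & D_{k+1} & E_6 & D_4 \\
\hline
\Delta_j & A_1 & B_k & B_k & C_k & F_4 & G_2
\end{array}
$$
The last column is the case where the monodromy has an orbit of length three. In every case some orbit is a single vertex or a pair of adjacent vertices, so $\min (-C_E^2)=2$. This shows $d_j = \kappa \, w(\Delta_j)$. Finally $\nu(\tilde \Delta_j) > \nu(\Delta_j)$ in the first two columns, and in all other cases the two numbers agree by definition.
\end{proof}

\begin{theorem} \label{theorem:technical}
In the Setup \ref{setup} we have
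$$
\hat c_2(Y) \cdot H^{2n-2} = \kappa \cdot \Big( 24 \, r_X - \sum_{j=1}^l w(\Delta_j) \, \nu(\tilde \Delta_j) \Big).
$$
\end{theorem}

\begin{proof}
The normal bundle of $\bar S$ in $Y$ is $N=\mathcal O_{\bar S}(H)^{\oplus (2n-2)}$, and the normal bundle of $S$ in $X$ is its pull-back. The canonical classes of $X$ and $Y$ are trivial, so the two normal sequences yield
\begin{align*}
c_2(X) \cdot D^{2n-2} &= e(S) - c_1(N)^2 + c_2(N), \\
\hat c_2(Y) \cdot H^{2n-2} &= e_{\rm orb}(\bar S) - c_1(N)^2 + c_2(N).
\end{align*}
Here $e$ is the topological Euler number and $e_{\rm orb}$ is the orbifold Euler number. A point of type $\C^2/K$ with $k$ exceptional curves contributes $k+1$ to $e(S)$ and $1/|K|$ to $e_{\rm orb}(\bar S)$. Therefore
$$
c_2(X) \cdot D^{2n-2} - \hat c_2(Y) \cdot H^{2n-2} = \sum_{j=1}^l d_j \, \nu(\tilde \Delta_j).
$$
Now apply \eqref{eqn:kappa} and Lemma \ref{lemma:folding}.
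\end{proof}

\begin{corollary} \label{cor:inequality}
Every exceptional family satisfies \eqref{eqn:main}. In particular $q(E) \geq -32 r_X$ for every prime divisor $E$.

If equality holds in \eqref{eqn:main}, the contraction $Y$ of Lemma \ref{lemma:contraction} is the quotient of an abelian variety by a finite group acting freely in codimension one. If moreover the family consists of one divisor, the singular locus of $Y$ has a unique component of codimension two, and it is of type $A_1$.
\end{corollary}

\begin{proof}
By Lemma \ref{lemma:contraction} we can assume that we are in the Setup \ref{setup}. Lemma \ref{lemma:folding} and the Theorems \ref{theorem:technical} and \ref{theorem:orbifold} give
$$
\sum_j w(\Delta_j) \, \nu(\Delta_j) \leq \sum_j w(\Delta_j) \, \nu(\tilde \Delta_j) \leq 24 \, r_X,
$$
and they describe the case where both inequalities are equalities. For one divisor with $q(E)<0$ the left hand side is $-\frac{3}{4} q(E)$.
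\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:uniform}]
The first bound follows from Corollary \ref{cor:inequality} and Lemma \ref{lemma:r}. For the second one we use \eqref{eqn:fujiki} and \eqref{eqn:sqrttd}:
$$
|E^{2n}| \leq 32^n \, (2n-1)!! \, c_X \, r_X^n < 32^n \, (2n-1)!! \, n! = 16^n \, (2n)!. \qedhere
$$
\end{proof}

\section{Proof of Theorem \ref{theorem:family}}

By Corollary \ref{cor:inequality} it remains to study the following situation:

\begin{setup} \label{setup2}
In the Setup \ref{setup}, assume that $n \geq 2$ and that $Y$ is the quotient of an abelian variety by a finite group acting freely in codimension one. Passing to the universal cover of the abelian variety we write $Y=V/\Gamma$, where $\Gamma$ is a discrete group of affine transformations of $V \simeq \C^{2n}$. Let $\Lambda \subset \Gamma$ be the lattice of all translations, and set $T:=V/\Lambda$. We identify $G:=\Gamma/\Lambda$ with the finite group of linear parts.

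Since $H^0(T, \Omega_T^2)^G \simeq H^0(X, \Omega^2_X)$, the space $V$ carries a unique $G$-invariant two-form up to a scalar, and this form is symplectic. The group $G$ lies in a maximal compact subgroup of $\mathrm{Sp}(V)$. Thus $V$ is a right vector space over the quaternions $\HH$ with a Hermitian form $\langle \cdot, \cdot \rangle$, and $G$ preserves both structures. By the uniqueness of the two-form, $V$ has no nontrivial $G$-invariant quaternionic subspace.

A mirror of $\Gamma$ is a fixed locus $M \subset V$ of complex codimension two of an element of $\Gamma$, and we call this element a reflection. The mirror is an affine quaternionic hyperplane, and a nonzero vector orthogonal to it is called a root. The order of $M$ is the order of its pointwise stabiliser $\Gamma_M$.
\end{setup}

The components $\Sigma_j$ correspond to the $\Gamma$-orbits of mirrors, and the transversal singularity along the image of $M$ is $\C^2/\Gamma_M$. Because of the resolution $\pi$, Theorem \ref{theorem:local} applies to the stabiliser $\Gamma_x$ of every point $x \in V$. We say that a set of roots is connected if it cannot be split into two nonempty orthogonal subsets.

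\begin{lemma} \label{lemma:vertex}
In the Setup \ref{setup2}, the group $\Gamma$ is generated by reflections. Let $M_1, \ldots, M_k$ be mirrors whose roots are $\HH$-linearly independent and connected. Then there is a point $x \in M_1 \cap \ldots \cap M_k$ such that $\Gamma_x$ is irreducible.
\end{lemma}

\begin{proof}
The variety $Y$ is simply connected, since $X$ is simply connected and $\pi$ has connected fibres. By \cite{Arm68} the group $\Gamma$ is generated by the stabilisers $\Gamma_x$, so the first statement follows from Theorem \ref{theorem:local}(a).

Let $W$ be the span of the $k$ roots. If $k<n$, there is a root that is neither contained in $W$ nor orthogonal to $W$: otherwise $W$ would be invariant under $G$. By induction we can therefore assume $k=n$. Then the mirrors meet in a point $x$. Suppose that $V$ is the sum of two $\Gamma_x$-invariant symplectic subspaces; we can take them to be orthogonal for the symplectic form. For a reflection $s \in \Gamma_x$, the image of $1-s$ is a symplectic plane and lies in one of the two summands. Our $n$ roots are connected and span $V$, so one summand is zero.
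\end{proof}

\begin{lemma} \label{lemma:kummer}
In the Setup \ref{setup2}, assume that $G$ is the standard group $\fS_{n+1}$ and that $\Gamma_x \rightarrow G$ is surjective for some $x \in V$. Then
$$
Y \simeq \{ (a_0, \ldots, a_n) \in A^{n+1} \ | \ \textstyle\sum a_i = 0 \}/\fS_{n+1}
$$
for an abelian surface $A$.
\end{lemma}

\begin{proof}
Choose $x$ as the origin, so that $\Gamma = \Lambda \rtimes \fS_{n+1}$ and $V=Q_n \otimes \C^2$. For a root $\alpha$ of the lattice $Q_n$ write
$$
\Lambda \cap (\alpha \otimes \C^2) = \alpha \otimes \Lambda_0.
$$
The group $\Lambda_0 \subset \C^2$ does not depend on $\alpha$, since $\fS_{n+1}$ acts transitively on the roots. A reflection of $\Gamma$ with linear part $s_\alpha$ has a fixed point, so its translation part lies in $\alpha \otimes \Lambda_0$. Hence the subgroup $(Q_n \otimes \Lambda_0) \rtimes \fS_{n+1}$ contains all the reflections. By Lemma \ref{lemma:vertex} it is equal to $\Gamma$. Thus $\Lambda_0$ is a lattice and $T = Q_n \otimes A$ with $A=\C^2/\Lambda_0$.
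\end{proof}

\begin{lemma} \label{lemma:dichotomy}
In the Setup \ref{setup2}, assume that $n \geq 3$. Then one of the following holds:
\begin{itemize}
\item the assumptions of Lemma \ref{lemma:kummer} are satisfied; or
\item there is an orthogonal decomposition $V=V_1 \oplus \ldots \oplus V_n$ into quaternionic lines that are spanned by roots and permuted by $G$.
\end{itemize}
\end{lemma}

\begin{proof}
Suppose first that some mirror has order at least three. In the standard examples, two distinct mirrors of order at least three have orthogonal roots. By Lemma \ref{lemma:vertex} and Theorem \ref{theorem:local}(b), the roots of any two such mirrors of $\Gamma$ are therefore proportional or orthogonal. Their span is $G$-invariant, so it is $V$ and we are in the second case.

From now on all mirrors have order two. Then every irreducible stabiliser is a Weyl group of type $A_n$ or $B_n$, acting on the quaternionic extension of its real reflection representation. Its roots can be rescaled so that all their products are real. By Lemma \ref{lemma:vertex} we obtain
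\begin{equation} \label{eqn:real}
\langle \alpha, \beta \rangle \langle \beta, \gamma \rangle \langle \gamma, \alpha \rangle \in \R
\end{equation}
for any three $\HH$-linearly independent connected roots of $\Gamma$. Note that this property does not depend on the scaling of the roots.

Fix an irreducible stabiliser, with root system $\Phi$ in the real form $V_\R \subset V$. We claim that every root $\alpha$ of $\Gamma$ is proportional to a vector of $V_\R$. This means that the $\R$-linear map
$$
\lambda \colon V_\R \rightarrow \HH, \qquad v \mapsto \langle \alpha, v \rangle
$$
has rank one. Suppose that its rank is at least two.

Call a plane of $V_\R$ admissible if it is spanned by two non-orthogonal elements of $\Phi$. The bivectors of the admissible planes span $\bigwedge^2 V_\R$: take $(e_0-e_i) \wedge (e_0-e_j)$ in type $A_n$, and $e_i \wedge (e_i-e_j)$ in type $B_n$. Hence $\lambda$ is injective on some admissible plane $\Pi$.

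We can assume that $\alpha \notin \Pi \otimes \HH$. Indeed, if $\alpha \in \Pi \otimes \HH$, then $\lambda$ factors through the orthogonal projection onto $\Pi$. Since $n \geq 3$, there is an admissible plane $\Pi' \neq \Pi$ that projects isomorphically onto $\Pi$. Up to the Weyl group and the order of the two planes, one takes
\begin{align*}
&{\rm span}(e_0-e_1, e_1-e_2), \quad {\rm span}(e_0-e_1, e_1-e_3) && \mbox{in type } A_n, \\
&{\rm span}(e_1, e_2), \quad {\rm span}(e_1-e_2, e_2-e_3) && \mbox{in type } B_n.
\end{align*}
Then $\lambda$ is injective on $\Pi'$. Moreover $\alpha \notin \Pi' \otimes \HH$, since otherwise $\alpha \in (\Pi \cap \Pi') \otimes \HH$ and $\lambda$ has rank one. So we replace $\Pi$ by $\Pi'$.

Let $\beta, \gamma \in \Phi$ be non-orthogonal roots that span $\Pi$. The roots $\alpha, \beta, \gamma$ are independent and connected, so \eqref{eqn:real} says that $\lambda(\beta) \overline{\lambda(\gamma)}$ is real. This is impossible because $\lambda(\beta)$ and $\lambda(\gamma)$ are linearly independent over $\R$. The claim is proved.

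Thus $G$ is an irreducible real reflection group on $V_\R$. The real roots of $\Gamma$ of length one form a $G$-stable set whose reflections generate $G$, so they are the root system of $G$. Choose a mirror of $\Gamma$ for each simple root. These $n$ mirrors meet in a point $x$, and $\Gamma_x \rightarrow G$ is an isomorphism. Hence $G$ has type $A_n$ or $B_n$. Type $A_n$ is the first case of the statement. In type $B_n$ the short roots give the decomposition of the second case.
\end{proof}

\begin{lemma} \label{lemma:hilbert}
In the second case of Lemma \ref{lemma:dichotomy} we have $Y \simeq (A/K)^{(n)}$, with $A$ and $K$ as in Example \ref{example:equality}(b).
\end{lemma}

\begin{proof}
{\em Step 1. We embed $\Gamma$ in a wreath product.}
Since its mirror has quaternionic codimension one, a reflection of $\Gamma$ is of one of two kinds. Either it acts on a single factor $V_i$, or it acts on two factors by
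$$
(x_i, x_j) \mapsto (\gamma x_j, \gamma^{-1} x_i)
$$
for an affine isomorphism $\gamma \colon V_j \rightarrow V_i$. The group $G$ permutes the factors transitively, so every transposition is induced by a reflection. We use reflections over $(1\,2), \ldots, (1\,n)$ to identify all the factors with $V_1$. Then $\Gamma$ contains the group $\fS_n$ that permutes the factors of $V=V_1^n$. Set
$$
\Gamma_1 := \{ \gamma \ | \ (\gamma, \gamma^{-1}, 1, \ldots, 1) \in \Gamma \}, \qquad
N := \{ \gamma \ | \ (\gamma, 1, \ldots, 1) \in \Gamma \} \subset \Gamma_1.
$$
On the first three factors we have
\begin{align*}
(\gamma, 1, \gamma^{-1}) (\delta, \delta^{-1}, 1) (1, \gamma^{-1}, \gamma) &= (\gamma \delta, (\gamma \delta)^{-1}, 1), \\
[(\gamma, \gamma^{-1}, 1), (\delta, 1, \delta^{-1})] &= ([\gamma, \delta], 1, 1).
\end{align*}
Hence $\Gamma_1$ is a group and $N$ contains its commutator subgroup. All the reflections lie in $\Gamma_1 \wr \fS_n$, so we obtain
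\begin{equation} \label{eqn:wreath}
\Gamma = \{ (\gamma_1, \ldots, \gamma_n) \, \sigma \in \Gamma_1 \wr \fS_n \ | \ \gamma_1 \cdots \gamma_n \in N \}.
\end{equation}

The group $\Gamma_1$ is discrete and cocompact because $\Gamma$ is. Its group of linear parts $K \subset \mathrm{SL}_2(\C)$ is finite, and it is nontrivial because $V_1$ is spanned by a root. Thus $V_1/\Gamma_1 = A/K$, where the torus $A$ is isogenous to a subtorus of $T$ and so is an abelian surface. We have to show that the abelian group $B:=\Gamma_1/N$ is zero. An element of $\Gamma_1$ that is not a translation has a fixed point, so $\Gamma_1$ is generated by the stabilisers $K_p$ of the points $p \in V_1$.

{\em Step 2. We show that $K_p \subset N$, unless $n=3$ and $|K_p|=2$.}
Assume $K_p \neq 1$, and let $P \subset \Gamma$ be the stabiliser of $(p, \ldots, p)$. By \eqref{eqn:wreath} it has $|K_p| \binom{n}{2}$ mirrors of the form $x_i=\gamma x_j$. Since $n \geq 3$, they form one orbit, and their roots are connected and span $V$. Thus $P$ is one of the standard examples by Theorem \ref{theorem:local}(b).

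If $K_p \cap N=1$, there are no other mirrors. Then $P \simeq \fS_{n+1}$ and $|K_p| \binom{n}{2}=\binom{n+1}{2}$, which forces $n=3$ and $|K_p|=2$.

If $K_p \cap N \neq 1$, there is a second and smaller orbit, consisting of $n$ mirrors of order $|K_p \cap N|$. Then $P \simeq K' \wr \fS_n$ for some $K'$. The size of the larger orbit gives $|K'|=|K_p|$, and the order of the mirrors in the smaller one gives $|K'|=|K_p \cap N|$. Hence $K_p \subset N$.

This proves $B=0$ for $n \geq 4$.

{\em Step 3. The case $n=3$.}
Call a singular point of $A/K$ bad if its stabiliser is not contained in $N$. By Step 2 a bad point $p$ is a node, and its involution defines a nonzero element $b_p \in B$. These elements generate $B$, so $B$ is a finite elementary abelian $2$-group. Suppose that $B \neq 0$.

A nontrivial character $\chi$ of $B$ defines a double cover of the K3 surface resolving $A/K$. It is branched exactly along the disjoint $(-2)$-curves over the bad points with $\chi(b_p)=-1$. By \cite{Nik75} the number of these curves is $8$ or $16$, and a K3 surface contains at most $16$ disjoint smooth rational curves. Since $V_1$ is spanned by a root, $N$ contains a nontrivial element with a fixed point. By Step 2 this gives a singular point of $A/K$ that is not bad. Hence the number is $8$ for every $\chi \neq 1$.

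By Fourier inversion, all the nonzero elements of $B$ occur equally often among the $b_p$. If $|B|=2$ we can therefore find two distinct bad points whose classes have sum zero. If $|B| \geq 4$ we can find three. Lift them to $V_1$, and add a general point in the first case. We obtain a point of $V_1^3$ whose coordinates lie in distinct $\Gamma_1$-orbits. By \eqref{eqn:wreath} its stabiliser is nontrivial and contains no reflection. This contradicts Theorem \ref{theorem:local}(a).
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem:family}]
The first two statements are contained in Corollary \ref{cor:inequality}. Assume that $n \geq 3$ and that equality holds, so that we are in the Setup \ref{setup2}. By the Lemmas \ref{lemma:kummer}, \ref{lemma:dichotomy} and \ref{lemma:hilbert}, the variety $Y$ is the contraction of one of the families in Example \ref{example:equality}. Two crepant resolutions of $Y$ are isomorphic in codimension one, so the induced birational map identifies the two families. The converse was checked in the example.
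\end{proof}

\section{Proof of Theorem \ref{theorem:main}}

\begin{proof}
The inequality is part of Corollary \ref{cor:inequality}, and Example \ref{example:equality}(a) gives equality. Assume conversely that $q(E)=-32 r_X$. By Corollary \ref{cor:inequality} we are in the Setup \ref{setup2}, the mirrors of $\Gamma$ form one orbit, and they have order two. It is enough to verify the assumptions of Lemma \ref{lemma:kummer}.

If $n \geq 3$ this follows from the Lemmas \ref{lemma:dichotomy} and \ref{lemma:hilbert}, because the singular locus of $(A/K)^{(n)}$ has at least two components of codimension two. So let $n=2$.

Denote by $R \subset G$ the set of linear parts of the reflections. It is a conjugacy class that generates $G$. Its elements are traceless Hermitian involutions of $\HH^2$. For two traceless Hermitian endomorphisms of $\HH^2$ one has
$$
st+ts = 2 \, (s,t) \, {\rm id}_V,
$$
where $(\cdot, \cdot)$ is a Euclidean scalar product. If $s,t \in R$, the left hand side preserves $\Lambda$, so $2(s,t) \in \Z$. Hence for distinct $s,t \in R$ we have
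$$
(s,t) \in \{ -1, -\tfrac{1}{2}, 0, \tfrac{1}{2} \}, \qquad tst = 2(s,t)\, t - s.
$$

{\em Step 1. The case where the value $\frac{1}{2}$ does not occur.}
If the value $-\frac{1}{2}$ does not occur either, the conjugacy class of $s$ is contained in $\{ \pm s\}$. Then $G$ preserves the eigenspaces of $s$, which is impossible. So there are $s,t \in R$ with $(s,t)=-\frac{1}{2}$, and $u:=tst=-s-t$ lies in $R$.

Any further element $z \in R$ has nonpositive product with each of $s,t,u$. Since $s+t+u=0$, these products vanish. Then $-s=zsz \in R$ and $(-s,t)=\frac{1}{2}$, which we have excluded. Thus $R=\{s,t,u\}$ and $G$ is the standard group $\fS_3$. Two mirrors with linear reflections $s$ and $t$ meet in a point, so Lemma \ref{lemma:kummer} applies.

In the remaining steps we assume that $(s,t)=\frac{1}{2}$ for some $s,t \in R$, and we derive a contradiction.

{\em Step 2. We show that $b_2(X)=4$ and $b_3(X)=0$.}
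Let $x$ be the intersection point of two mirrors with linear reflections $s$ and $t$. We have $(st)^3=-1$, so $\Gamma_x$ is irreducible and contains a dihedral group of order twelve. All its reflections have order two. By Theorem \ref{theorem:local}(c) it does not preserve a Lagrangian subspace, and so neither does $G$.

It follows that $V$ is irreducible as a complex representation of $G$. Indeed a nontrivial invariant complex subspace $U$ satisfies $V=U \oplus Uj$, so it is a plane. It is not Lagrangian, and it is not symplectic since the invariant two-form is unique. By Schur's lemma $H^{1,1}(T)^G$ is a line, so $H^2(T, \Q)^G$ has dimension three.

Let $M \subset T$ be the image of a mirror through $x$, and let $G_M \subset G$ be the subgroup preserving $M$. The surface $M/G_M$ is the normalisation of $\pi(E)$. Since $Y$ is $\Q$-factorial, $E$ is the whole exceptional locus of $\pi$. Hence $\pi$ is semismall, and the decomposition theorem gives
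$$
H^k(X, \Q) \simeq H^k(T, \Q)^G \oplus H^{k-2}(M, \Q)^{G_M} \qquad \mbox{for } k \leq 3.
$$
Thus $b_2(X)=4$. The element of $\Gamma_x$ with linear part $-1$ preserves $M$, and it acts by $-1$ on $H^3(T, \Q)$ and on $H^1(M, \Q)$. Thus $b_3(X)=0$.

{\em Step 3. We show that the $61$-adic valuation of $c_X$ is odd.}
Every hyperk\"ahler fourfold satisfies $c_4=48+12b_2-3b_3$ and $3c_2^2-c_4=2160$ (cf. \cite{Gua01}). In our case $c_4=96$ and $c_2^2=752$. By \eqref{eqn:sqrttd} we get
$$
\frac{c_X \, r_X^2}{2} = \int_X \td(X)^{1/2} = \frac{7c_2^2-4c_4}{5760} = \frac{61}{72}.
$$
Since $r_X$ is rational, the claim follows.

{\em Step 4. Conclusion.}
The group $\Gamma_x$ contains a reflection with linear part $-s$. Since $R$ is a conjugacy class, there is a $g \in G$ with $gsg^{-1}=-s$. Let $T_+$ and $T_-$ be the abelian surfaces in $T$ given by the two eigenspaces of $s$. The linear map $g$ exchanges them, and the isogeny $T_+ \times T_- \rightarrow T$ has degree $2^a$ for some $a \geq 0$.

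Let $h \in H^2(T, \Z)^G$ be the pull-back of $H$. It is invariant under $s$, so its pull-back to $T_+ \times T_-$ has no mixed K\"unneth component. It is invariant under $g$, so its restrictions to $T_+$ and $T_-$ have the same self-intersection $m>0$. Therefore
$$
6 m^2 = 2^a \int_T h^4 = 2^a \, |G| \, D^4 = 3 \cdot 2^a \, |G| \, c_X \, q(D)^2.
$$
The group $\mathrm{GL}_8(\Z)$ has no element of order $61$, so $61$ does not divide $|G|$. Hence the $61$-adic valuation of $c_X$ is even, which contradicts Step 3.
\end{proof}

\end{document}
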